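# Finite time blow-up near stable Lane–Emden stars

Claude

*Autonomous unpublished manuscript*

**Abstract.** The gaseous Lane–Emden stars with adiabatic index $4/3<\gamma<2$ are linearly stable, and they are known to be nonlinearly stable on the condition that the perturbed solution exists for all time. We prove that for classical solutions this condition can fail. There is a sequence of indices $\gamma\to5/3$ for each of which the star has radial perturbations, arbitrarily small in norms of any prescribed order, that develop a singularity in finite time. The gas stays uniformly close to equilibrium, but a sound wave amplified by a resonant pulsation breaks in the outer layers of the star.

## 1 Introduction

A ball of gas in vacuum, held together by gravity and supported by pressure, obeys the *Euler–Poisson system*
$$\partial_t\rho+\nabla\cdot(\rho\mathbf u)=0,\qquad\rho\frac{D\mathbf u}{Dt}+\nabla p+\rho\nabla\phi=\mathbf 0,\qquad\Delta\phi=4\pi\rho,\qquad p=\rho^\gamma \tag{1.1}$$
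in $\mathbb R^3$. Here $\rho$ is the density, $\mathbf u$ the velocity and $\phi$ the gravitational potential, which vanishes at infinity. The boundary of the gas moves with the fluid. On it we impose the *physical vacuum condition*: $\rho^{\gamma-1}$ vanishes, with a finite non-zero normal derivative.

The spherical equilibria $(\bar\rho,\mathbf 0)$ are the *Lane–Emden stars*. For each $\gamma\in(6/5,2)$ there is one up to scaling, and it has a finite radius $R$. We ask whether a sufficiently small smooth perturbation of a stable star remains smooth.

### 1.1 History and Background

Local existence in the physical vacuum setting was proved by Coutand and Shkoller [6] and by Jang and Masmoudi [14], and with gravity by Gu and Lei [9]. Luo, Xin and Zeng [22] proved uniqueness of classical solutions.

The gaseous stars are linearly stable for $4/3<\gamma<2$ and unstable for $6/5<\gamma<4/3$, see [17, 13]. Jang [12] proved nonlinear instability in the second range. For liquid stars, Lam [15, 16] found that stability also depends on the central density, and Hao and Miao [11] proved nonlinear instability at large central density.

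In the stable range, Rein [24] and Luo and Smoller [21] proved nonlinear stability in an energy distance, for as long as a solution exists. Lin, Wang and Zhu [18] removed this proviso for radial *weak* solutions. As noted in [15], the question for classical solutions has remained open.

The known singular solutions do not decide it. Those of Goldreich and Weber [7], of Guo, Hadžić, Jang and Schrecker [10] and of Chen and Lin [3] describe gravitational collapse, which conservation of energy excludes when $\gamma>4/3$. The blow-up theorem of Makino and Perthame [23] concerns a class of solutions that excludes the physical vacuum. Nor can one simply appeal to the steepening of small waves, as in Sideris [26] and Christodoulou [4]. The stratification of a star is dispersive, and for data that are small in high norms it acts long before steepening does.

### 1.2 Statement of main result and plan for the paper

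**Definition 1.1.** A radial solution of (1.1) is *classical* on $[0,T)$ if the gas fills a ball, $\rho^{\gamma-1}$ and $\mathbf u$ are smooth inside it and $C^1$ up to its boundary, and the physical vacuum condition holds.

Suppose the solution has the same mass as $\bar\rho$. Let $\eta(t,y)$ be the radius of the sphere that encloses the mass which $\bar\rho$ has within radius $y$. We say the solution is *$(k,\epsilon)$-close* to the star at time $t$ if
$$\sum_{i+j\le k}\big\|\partial_t^j(\bar\rho^{\gamma-1}\partial_y)^i(\eta-y)(t,\cdot)\big\|_{C^1([0,R])}\le\epsilon .$$

The spatial derivatives are weighted because the equilibrium itself is not smooth at its surface.

**Theorem 1.2.** *There is a sequence $\gamma_N\in(4/3,5/3)$ with $\gamma_N\to5/3$ such that the following holds for each $\gamma=\gamma_N$. Let $\bar\rho$ be a Lane–Emden star and let $k\in\mathbb N$. There is a constant $C$ such that, for every sufficiently small $\epsilon>0$, (1.1) has a classical solution with the same mass as $\bar\rho$ on an interval $[0,T)$, where $T\le C\epsilon^{-1}\ln(1/\epsilon)$, and*

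i. *the solution is $(k,C\epsilon)$-close to the star at $t=0$;*

ii. *$|\mathbf u|+|\rho^{\gamma-1}-\bar\rho^{\gamma-1}|\le C\epsilon$ in the gas for all $t<T$;*

iii. *$\displaystyle\limsup_{t\to T}\big(\|\nabla\mathbf u(t)\|_{L^\infty}+\|\nabla\rho^{\gamma-1}(t)\|_{L^\infty}\big)=\infty$.*

So global stability in the class of classical solutions is false as a statement about the range $4/3<\gamma<2$, even in spherical symmetry and however many derivatives are assumed small. To our knowledge this is the first singularity obtained from arbitrarily small smooth perturbations of a stable star. The theorem covers only the sequence $\gamma_N$. It does not decide the other indices, including $5/3$ itself, or the liquid case.

The proof has three ingredients.

- For $\gamma=\gamma_N$, the time sound takes to travel from the centre to the surface and back is an exact multiple of the period of one radial mode.
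- If this mode is excited with amplitude $\epsilon$, one sound ray becomes attracting. The frequency of a pulse on this ray grows like $e^{\epsilon\mu t}$ with $\mu>0$, however small the pulse is at first. This mechanism is known for the linear wave equation with a vibrating wall, see Cooper [5] and de la Llave and Petrov [20].
- Before it breaks, the pulse undergoes about $1/\epsilon$ strongly nonlinear reflections at the surface. We control them with a version of the hodograph transformation by which Carrier and Greenspan [2] linearised shallow water waves on a beach. In the new variables the solution stays regular, and the singularity is the failure of the transformation to be invertible.

We also use approximate solutions of high order, as Grenier [8] did for instability problems.

In section 2 we find the indices $\gamma_N$. Section 3 introduces the new variables, and section 4 constructs the pulsation. Section 5 contains the linear estimates and the pulse. Theorem 1.2 is proved in section 6.

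## 2 Lane–Emden stars and their spectrum

### 2.1 Basic properties

Let $\alpha=1/(\gamma-1)\in[3/2,7/4]$. After a change of units, the radial form of (1.1) is
$$\rho_t+\frac{(r^2\rho u)_r}{r^2}=0,\qquad u_t+uu_r+h_r+\frac m{r^2}=0,\qquad\rho=h^\alpha,\qquad m=\int_0^r\rho s^2\,ds. \tag{2.1}$$
By scaling we may take the star to be $h=w$, where $w''+2w'/z+w^\alpha=0$ on $[0,R]$, $w(0)=1$ and $w(R)=0$. We write $\bar\rho(z)$ and $\bar m(z)$ for its density and mass function, and set
$$g=\frac{\bar m}{z^2}=-w',\quad c=\sqrt{\frac w\alpha},\quad x=\int_0^z\frac{dz}c\in[0,\ell],\quad\xi=zc,\quad\sigma=\bar\rho cz^4,\quad q_0=\Big(\frac3\alpha-1\Big)\frac gz .$$
We use $z$ and the acoustic coordinate $x$ interchangeably. Note that $g'=\bar\rho-2g/z$, and that $\xi$ is comparable to the distance $s$ from $x$ to the nearer end of $[0,\ell]$.

The function $w$ is smooth and even at $z=0$. Its equation shows that $(R-z)^iw^{(i+3)}$ is bounded for all $i$. Hence near each end
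$$\sigma=s^{2\nu+1}\sigma_0(s^2),\qquad\nu=\tfrac32\text{ at }x=0,\qquad\nu=\alpha\text{ at }x=\ell, \tag{2.2}$$
where $\sigma_0>0$ and all the functions $y^i\sigma_0^{(i+2)}(y)$ are bounded.

Let $\mathcal A_0$ be the algebra of functions $f$ such that every $(\xi\partial_x)^if$ is continuous on $[0,\ell]$. Let $\mathcal A_1=\{f\in\mathcal A_0:f_x/\xi\in\mathcal A_0\}$. Since $f_x/\xi=f_z/z$, the functions $z^2,w,\bar\rho,g/z,\xi_x$ and $\xi\sigma_x/\sigma$ lie in $\mathcal A_1$.

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\sigma\,dx)$. Define $\mathcal Hf=(\sigma\xi)^{-1}\int\sigma f\,dx$, the integral being over the interval between $x$ and the nearer end. By (2.2) this is a Hardy average. It is bounded on $L^2(\sigma\,dx)$, and it preserves the bounds $|f|\lesssim\xi^{-a}$ and $|f|\lesssim(1+\Lambda\xi)^{-a}$ for $0\le a\le2$. Near each end it preserves continuity, $\mathcal A_0$ and $\mathcal A_1$. The Cauchy–Schwarz inequality gives
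$$|f|\lesssim\xi^{-\alpha}(\|f\|+\|f_x\|). \tag{2.3}$$

The radial pulsation operator is
$$L\varphi=-\sigma^{-1}(\sigma\varphi_x)_x+q_0\varphi ,$$
with form domain $H^1(\sigma\,dx)$. It has compact resolvent and simple eigenvalues. These are positive because $q_0>0$, and we call their square roots *eigenfrequencies*. Integrating the equation and using $\mathcal H$ and (2.3), we see that for $\varphi\in H^1(\sigma\,dx)$,
$$(L-\lambda^2)\varphi\in\mathcal A_1\quad\Longrightarrow\quad\varphi,\ \varphi_x/\xi,\ \varphi_{xx}\in\mathcal A_1. \tag{2.4}$$

### 2.2 Asymptotics of the eigenfrequencies

Expansions of the following kind are classical in asteroseismology [27]. We need the sign of the second term. Constants in the rest of this section are uniform in $\alpha$.

**Lemma 2.1.** *For $\alpha$ near $3/2$ and $\lambda$ large, there is a continuous function $D(\lambda,\alpha)$ such that $\lambda$ is an eigenfrequency if and only if $\lambda\ell/\pi+D\in\mathbb Z$. Moreover*
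$$D=-\tfrac12\big(\alpha-\tfrac32\big)+\frac{a(\alpha)}\lambda+O(\lambda^{-2}),$$
*where $a$ is continuous and positive.*

*Proof.* For $\Phi=\sigma^{1/2}\varphi$ the eigenvalue equation is $-\Phi_{xx}+V\Phi=\lambda^2\Phi$, with $V=(\sigma^{1/2})_{xx}/\sigma^{1/2}+q_0$. By (2.2), on each half of the interval $V=(\nu^2-\frac14)s^{-2}+V_0$ with $V_0$ Lipschitz.

Let $j_\nu(y)$ and $n_\nu(y)$ be the Bessel functions $J_\nu$ and $Y_\nu$ multiplied by $\sqrt{\pi y/2}$. The solution that is admissible at the given end satisfies
$$\Phi(s)=j_\nu(\lambda s)+\frac1\lambda\int_0^s\big(n_\nu(\lambda s)j_\nu(\lambda s')-j_\nu(\lambda s)n_\nu(\lambda s')\big)V_0(s')\Phi(s')\,ds'.$$
Gronwall's inequality gives
$$|\Phi-j_\nu(\lambda s)|\lesssim\lambda^{-1}\min(1,\lambda s)^2,\qquad|\lambda^{-1}\Phi_s-j_\nu'(\lambda s)|\lesssim\lambda^{-1}\min(1,\lambda s). \tag{2.5}$$
Insert this in the integral, and use that $j_\nu^2-\frac12$ and $j_\nu n_\nu$ have bounded primitives. By Hankel's expansion, at $s=\ell/2$ we get $(\Phi,-\Phi_s/\lambda)=(\cos\theta,\sin\theta)+O(\lambda^{-2})$, where
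$$\theta=\frac{\lambda\ell}2-\frac{(2\nu+1)\pi}4-\frac1{2\lambda}\,\mathrm{f.p.}\!\int_0^{\ell/2}V\,ds$$
and f.p. denotes the finite part. The solutions from the two ends match exactly when their polar angles add up to a multiple of $\pi$. This gives the expansion, with $a=-\frac1{2\pi}\,\mathrm{f.p.}\int_0^\ell V\,dx$.

When $\alpha=3/2$, $\sigma$ is a multiple of $\xi^4$, $q_0=g/z$ and $\xi_{xx}=-\frac13(g/z+\bar\rho)\xi$. Therefore
$$V=-2(\xi_x/\xi)_x-\tfrac13(4\bar\rho+g/z).$$
At the ends $\xi_x/\xi=\pm1/s+O(s)$, so the first term has finite part integral zero. Hence $a(3/2)>0$. ∎

**Proposition 2.2 (Resonant indices).** *There is a constant $\omega_*$, and for each large integer $N$ a number $\alpha_N$ with $0<\alpha_N-3/2\lesssim1/N$, such that for $\alpha=\alpha_N$ and $\omega=N\pi/\ell$:*

i. *$\omega$ is an eigenfrequency, and $j\omega$ is not for any integer $j\ge2$;*

ii. *$\omega$ is neither the sum nor the difference of two eigenfrequencies larger than $\omega_*$.*

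*Proof.* The function $\alpha\mapsto D(N\pi/\ell(\alpha),\alpha)$ is positive at $3/2$ and negative at $3/2+C/N$ for a large constant $C$. Let $\alpha_N$ be a zero in between. Then $\omega$ is an eigenfrequency and
$$D(\lambda)=a(\lambda^{-1}-\omega^{-1})+O(\lambda^{-2}+\omega^{-2}).$$
So $D(j\omega)\in(-1,0)$ for $j\ge2$, which proves i.

Let $\omega_*$ be large. If $\lambda+\lambda'=\omega$ with $\lambda,\lambda'>\omega_*$, then $1/\lambda+1/\lambda'\ge4/\omega$, so $D(\lambda)+D(\lambda')\in(0,1)$. If $\lambda>\omega_*$, Lemma 2.1 gives
$$D(\lambda)-D(\lambda+\omega)=\frac{a\omega}{\lambda(\lambda+\omega)}+O(\lambda^{-2})\in(0,1).$$
For eigenfrequencies these two quantities would be integers. ∎

We set $\gamma_N=1+1/\alpha_N$. From now on $\alpha=\alpha_N$ with $N$ large.

## 3 The equations in hodograph coordinates

### 3.1 The change of variables

Near the surface we will label the state of a fluid particle by the time and radius at which it would be at rest if it fell freely. Near the centre we keep Eulerian coordinates.

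Fix a smooth function $\vartheta(z/R)$ with values in $[0,1]$, equal to $0$ for $z\le R/3$ and to $1$ for $z\ge2R/3$. Put
$$\kappa=\vartheta/g,\qquad k_1=\kappa z^2,\qquad k_2=(1-\vartheta)\bar\rho/c^2 .$$
Given $(\tau,z)\in\mathbb R\times[0,R]$ and small numbers $p,b$, let
$$\tfrac13r_0^3=\tfrac13z^3+k_1b,\qquad\rho_0=\bar\rho+k_2b .$$
Define $(t,r,u)$ as the time-one value of the flow
$$\dot t=-\kappa p,\qquad\dot r=-\kappa pu,\qquad\dot u=pz^2/r^2$$
starting from $(\tau,r_0,0)$. Define $\rho$ by $\rho r^2\,\partial r/\partial r_0=\rho_0r_0^2$, and put $h=\rho^{1/\alpha}$. To first order in $(p,b)$,
$$t=\tau-\kappa p,\qquad r=z+\kappa b,\qquad u=p,\qquad h=w+(1-\vartheta)b. \tag{3.1}$$

Regard $t$ and $r$ as functions of $(\tau,z,p,r_0)$. Changing $p$ moves us along the flow, so $r_p-ut_p=0$. Thus
$$\rho r^2(dr-u\,dt)=\rho_0\,d(\tfrac13r_0^3)+\rho r^2e\,dz-\rho r^2u\,d\tau,\qquad e:=r_z-ut_z=O(p^2).$$
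Expanding the first term with $\bar\rho'=-\bar\rho g/c^2$, we get
$$\rho r^2(dr-u\,dt)=d(\bar m+\Pi)+\bar\rho z^2\big(c^{-2}B\,dz-v\,d\tau\big), \tag{3.2}$$
where
$$\Pi=\bar\rho k_1b+\tfrac12k_1k_2b^2,\qquad v=\frac{\rho r^2u}{\bar\rho z^2},\qquad B=b+\frac{c^2}{\bar\rho z^2}\Big(\tfrac12(k_2k_1'-k_2'k_1)b^2+\rho r^2e\Big).$$
Since $(v,B)=(p,b)$ to first order, we may use $(v,B)$ in place of $(p,b)$.

Where $\vartheta=1$, the flow is free fall in the field $\bar m(z)/r^2$. There $e$ comes only from the derivative of $\bar m$, so $B-b$ contains the factor $w\bar\rho$.

Our unknown is a single function $\zeta(\tau,z)$. We set
$$v=z\zeta_\tau,\qquad B=-\frac{c^2(\bar\rho z^3\zeta)_z}{\bar\rho z^2}=(gz-3c^2)\zeta-\xi\zeta_x,\qquad m=\bar m+\Pi-\bar\rho z^3\zeta. \tag{3.3}$$
By (3.2), $dm=\rho r^2(dr-u\,dt)$. This is the continuity equation together with the definition of $m$. At $z=R$ we have $h=0$ and $m=\bar m(R)$. Dividing (3.2) by $\bar\rho$ shows that also $r_\tau=ut_\tau$ there, so the boundary moves with the fluid.

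What remains is the momentum equation. It reads $\mathcal M(\zeta)=0$, where
$$z\,\mathcal M(\zeta)\,d\tau\wedge dz:=du\wedge dr+dt\wedge d\big(\tfrac12u^2+h\big)+\frac m{r^2}\,dt\wedge dr. \tag{3.4}$$
A solution of $\mathcal M(\zeta)=0$ gives a solution of (2.1) wherever $\mathcal J:=t_\tau r_z-t_zr_\tau\ne0$. The operator $\mathcal M$ commutes with time reversal. From (3.1) and (3.3),
$$\mathcal M(0)=0,\qquad\mathcal M'(0)\zeta=z^{-1}(v_\tau+B_z)-\bar\rho\zeta=\zeta_{\tau\tau}+L\zeta .$$

### 3.2 Structure of the equation

We write
$$Y\zeta=(\zeta,\ \zeta_\tau,\ \xi\zeta_x,\ \xi\zeta_{\tau x},\ \xi^2\zeta_{\tau\tau},\ \xi^2\zeta_{xx}),\qquad Z\zeta=(\zeta,\ \zeta_\tau,\ \zeta_x/\xi,\ \xi\zeta_{\tau x},\ \zeta_{\tau\tau},\ \zeta_{xx}).$$
When the wave breaks, $Z\zeta$ will be of order one while $Y\zeta$ stays small. The next proposition says that every nonlinear term contains a factor from $Y\zeta$.

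**Proposition 3.1.** *Suppose $Y\zeta$ is small.*

i. *$\mathcal M(\zeta)=F(x,Y\zeta)\cdot Z\zeta$, where $F$ is smooth in $Y$ with values in $\mathcal A_0$.*

ii. *The linearised operator has the form*
$$\mathcal M'(\zeta)\varphi=(A\varphi_\tau+S\varphi_x)_\tau-\sigma^{-1}\big(\sigma(G\varphi_x-S\varphi_\tau)\big)_x+q\varphi. \tag{3.5}$$
*Here $A-1$, $G-1$ and $S/\xi$ are smooth functions of $Y\zeta$, and $q-q_0$ is a smooth function of $Z\zeta$. These functions have values in $\mathcal A_0$ and vanish at $0$.*

iii. *If $Z\zeta$ is smooth in $\tau$ with values in $\mathcal A_1$, then so are $\mathcal M(\zeta)$, $A$, $G$, $\xi S$ and $q$.*

*Proof.* Consider first the region $\vartheta=1$. The right side of (3.4) equals
$$\Big(du+\frac{\bar m}{r^2}dt\Big)\wedge(dr-u\,dt)+dt\wedge dh+\frac{m-\bar m}{r^2}\,dt\wedge dr .$$
The first term is annihilated by the free fall direction $\partial_p$. The function $h$ contains the factor $w$, and $m-\bar m$ contains the factor $\bar\rho$. So the coefficients of $d\tau\wedge dv$ and $dv\wedge dB$ vanish at $z=R$. Hence
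$$z\mathcal M=M_0+M_1B_z+M_2v_\tau+M_3B_\tau+M_4v_z+M_5(v_\tau B_z-v_zB_\tau).$$
The $M_i$ are smooth functions of $(\zeta,v,B)$ with values in $\mathcal A_1$, and $M_4/\xi^2$ and $M_5/\xi^2$ have values in $\mathcal A_0$. By (3.3),
$$v_z=\zeta_\tau+\frac{\xi\zeta_{\tau x}}{c^2},\quad B_\tau=(gz-3c^2)\zeta_\tau-\xi\zeta_{\tau x},\quad\frac{B_z}z=\frac{(gz-3c^2)'}z\zeta+(gz-3c^2-\xi_x)\frac{\zeta_x}\xi-\zeta_{xx}.$$

Substituting these gives i. It also gives the claims in ii and iii about the coefficients $A$, $2S$, $-G$, $q$ of $\varphi_{\tau\tau}$, $\varphi_{\tau x}$, $\varphi_{xx}$, $\varphi$ in $\mathcal M'(\zeta)\varphi$.

Where $\vartheta=0$ we have $\rho=\bar\rho(1+B/c^2)$, $u=z\zeta_\tau\bar\rho/\rho$ and
$$\mathcal M=z^{-1}\big(u_\tau+(\tfrac12u^2+h-w)_z\big)-\bar\rho\zeta, \tag{3.6}$$
and the same claims follow by inspection. In the remaining region $\xi$ is bounded below, so there is nothing to check.

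It remains to prove the divergence form (3.5). The momentum equation is the Euler–Lagrange equation for $m(t,r)$ of the action
$$\iint\Big(\tfrac12\rho u^2-\tfrac\alpha{\alpha+1}\rho h+\tfrac12m^2r^{-4}\Big)r^2\,dr\,dt .$$
By (3.2) and (3.3), a variation $\varphi$ of $\zeta$ changes $m$ at fixed $(t,r)$ by
$$\delta m-\rho r^2(\delta r-u\,\delta t)=-\bar\rho z^3\varphi. \tag{3.7}$$
So where $\mathcal J\neq0$, the variation of the action is $-\iint\mathcal M(\zeta)\varphi\,\sigma\,dx\,d\tau$. Thus $\mathcal M'(\zeta)$ is formally symmetric with respect to $\sigma\,dx\,d\tau$. This is an identity between analytic functions of the derivatives of $\zeta$, so it holds also where $\mathcal J=0$. A symmetric operator with the above coefficients has the form (3.5). ∎

**Lemma 3.2.** *Let $\zeta_{\tau\tau}+L\zeta=0$, with $v$ and $B$ as in (3.3). The characteristic speeds of $\mathcal M'(\epsilon\zeta)$ are $dx/d\tau=\pm1+\epsilon(a_1\pm a_0)+O(\epsilon^2)$, where*
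$$a_0=\Big(\frac{1-\vartheta}{2w}-\kappa'\Big)B-\kappa\bar\rho z\zeta,\qquad a_1=\Big(\frac{1-\vartheta}{c^2}+\frac{2\kappa}z-\kappa'\Big)cv .$$

*Proof.* By (3.7), the characteristics of $\mathcal M'$ at a solution are the sound rays $dr=(u\pm\sqrt{h/\alpha})\,dt$. Since $\mathcal M(\epsilon\zeta)=O(\epsilon^2)$, the same holds at $\epsilon\zeta$ to first order. By (3.1), the first order term of $dz/d\tau$ is
$$v-\kappa B_\tau-c^2(\kappa v)_z\pm c\Big(\frac{(1-\vartheta)B}{2w}-\kappa v_\tau-(\kappa B)_z\Big).$$
Now use $B_\tau=gv-c^2(v_z+2v/z)$ and $v_\tau+B_z=\bar\rho z\zeta$, and divide by $c$. ∎

## 4 A resonant pulsation

Let $\Phi$ be the eigenfunction of frequency $\omega$, normalised by (2.5) at the centre. Put
$$\zeta_1=\omega^{-1}\sigma^{-1/2}\Phi\cos\omega\tau .$$
Its energy is bounded uniformly in $N$. For this solution write $a_0=\hat a_0(x)\cos\omega\tau$ and $a_1=\hat a_1(x)\sin\omega\tau$.

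We integrate the speeds along the outgoing and the incoming leg, using $\omega\ell=N\pi$. A characteristic that leaves the centre at time $\theta$ returns to it at time
$$\theta+2\ell-2\epsilon I\cos\omega\theta+O(\epsilon^2),\qquad I=\int_0^\ell(\hat a_0\cos\omega x+\hat a_1\sin\omega x)\,dx. \tag{4.1}$$

**Lemma 4.1.** *As $N\to\infty$, $I$ converges to a non-zero limit.*

*Proof.* Let $n=\sigma^{1/2}/\xi$ and $\tilde\Phi=(n\Phi)_x/(\omega n)$. Then $ncv=-\Phi\sin\omega\tau$ and $nB=-\tilde\Phi\cos\omega\tau$. By Lemma 3.2,
$$-I=\int_0^\ell\big(W_0\tilde\Phi\cos\omega x+W_1\Phi\sin\omega x\big)dx+O(\omega^{-1}),$$
where
$$W_0=\frac1n\Big(\frac{1-\vartheta}{2w}-\kappa'\Big),\qquad W_1=\frac1n\Big(\frac{1-\vartheta}{c^2}+\frac{2\kappa}z-\kappa'\Big).$$
Near the surface $\kappa'=2\kappa/z-\kappa^2\bar\rho$. So, up to functions that are bounded and of bounded variation uniformly in $N$,
$$W_0=\frac{c_1}x-\frac{c_2}{(\ell-x)^{\alpha-1/2}},\qquad W_1=\frac{c_3}x,$$
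where $c_1,c_2,c_3$ have positive limits as $N\to\infty$.

Matching at $x=\ell/2$ shows that on the outer half, $\Phi$ is $(-1)^N+O(1/\omega)$ times the solution in (2.5). We have $j_\nu'+(\nu-\frac12)j_\nu/y=j_{\nu-1}$, $j_{1/2}(y)=\sin y$ and $\alpha-3/2=O(1/\omega)$. Hence
$$\tilde\Phi=\sin\omega x+O\big(\omega^{-1}\min(1,\omega\xi)^{1/2}\big).$$
On the inner half, $\Phi$ is approximated as in (2.5) by $j_{3/2}(\omega x)=\frac{\sin\omega x}{\omega x}-\cos\omega x$. On the outer half, $\Phi=-\cos\omega x+O((1+\omega\xi)^{-1})$.

The errors and the terms of bounded variation contribute $o(1)$. For the singular terms we use $\omega^{\alpha-3/2}\to1$, $\sin2\omega x=-\sin2\omega(\ell-x)$ and
$$\int_0^\infty\frac{\sin y\cos y}y\,dy=\frac\pi4,\qquad\int_0^\infty\frac{\sin^2y}{y^2}\,dy=\frac\pi2 .$$
We obtain $-I=\frac\pi4(c_1+c_2+c_3)+o(1)$. ∎

We define $\mu=\omega|I|/\ell$. It is comparable to $\omega$, uniformly in $N$. From here on, implicit constants are independent of $\epsilon$, but unless stated otherwise they may depend on the other parameters.

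**Proposition 4.2.** *For every $n_1$ and small $\epsilon$ there is a function $\zeta_p=\sum_{i=1}^{n_1}\epsilon^i\zeta_i$ with the following properties.*

i. *Each $\zeta_i$ is an even trigonometric polynomial in the phase $\omega_\epsilon\tau$, where $\omega_\epsilon=\omega+O(\epsilon^2)$. The function $\zeta_1$ is the mode above, taken with this phase. Each $Z\zeta_i$ has values in $\mathcal A_1$.*

ii. *$|\partial_\tau^j\mathcal M(\zeta_p)|\lesssim\epsilon^{n_1+1}$ for all $j$.*

iii. *$\mathcal M'(\zeta_p)$ has a periodic characteristic $x_*(\tau)$, reflected at both ends, along which the return map has derivative $1-2\ell\mu\epsilon+O(\epsilon^2)$.*

*Proof.* We use Lindstedt's method. At order $\epsilon^i$, the coefficient of $\cos j\omega_\epsilon\tau$ must solve $(L-j^2\omega^2)\varphi=f$, where $f\in\mathcal A_1$ is already known. For $j\ne1$ this is possible, because $L>0$ and by Proposition 2.2 i. For $j=1$ we choose the next coefficient of $\omega_\epsilon$ so that $f$ is orthogonal to the kernel. At order $\epsilon^2$ only $j=0,2$ occur, so $\omega_\epsilon-\omega=O(\epsilon^2)$. The regularity follows from (2.4) and Proposition 3.1 iii.

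By (4.1), the return map acts on the phase modulo $2\pi$ as $\theta\mapsto\theta-2\epsilon\omega I\cos\theta+O(\epsilon^2)$, with the error in $C^1$. This circle map has a fixed point with derivative $1-2\epsilon\omega|I|+O(\epsilon^2)$. ∎

## 5 Linear estimates

### 5.1 General estimates

Let $P=\mathcal M'(\zeta)$, where $Y\zeta$ is small and $Z\zeta$ is smooth in $\tau$ with values in $C([0,\ell])$. Source terms $f$ will be smooth in $\tau$ with values in $C([0,\ell])$, and will vanish for $\tau\le-2$. We write $\varphi_j=\partial_\tau^j\varphi$ and $f_j=\partial_\tau^jf$, and define
$$E[\varphi]=\frac12\int(A\varphi_\tau^2+G\varphi_x^2+q_0\varphi^2)\sigma\,dx,\qquad\mathbf E_j=\sum_{i\le j}E[\varphi_i]^{1/2},$$
$$\mathcal C[\varphi]=-\frac12\int(A_\tau\varphi_\tau^2+2S_\tau\varphi_\tau\varphi_x-G_\tau\varphi_x^2)\sigma\,dx .$$

Differentiate $P\varphi=f$ $j$ times and test with $\varphi_{j+1}$. In the commutator terms that contain $\partial_x\varphi_{j+1}$, integrate by parts in $\tau$. This gives
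$$\frac d{d\tau}\big(E[\varphi_j]+O_j\big)=(2j+1)\mathcal C[\varphi_j]-\langle(q-q_0)\varphi_j,\varphi_{j+1}\rangle+\langle f_j,\varphi_{j+1}\rangle+O_j', \tag{5.1}$$
where
$$|O_j|+|O_j'|\lesssim\sum_{i<j}\ \sum_{l=1}^{j-i+1}\sup_x|\partial_\tau^l(A,G,S,q)|\;\mathbf E_i\,E[\varphi_j]^{1/2}.$$

These identities also hold for Galerkin approximations. So $P\varphi=f$ has a unique weak solution $\varphi=P^{-1}f$ vanishing for $\tau\le-2$, and it is smooth in $\tau$ with values in $H^1(\sigma\,dx)$. Integrating (3.5) from the nearer end gives
$$G\varphi_x-S\varphi_\tau=\pm\xi\,\mathcal H\big((A\varphi_\tau+S\varphi_x)_\tau+q\varphi-f\big).$$
We differentiate this in $\tau$, and solve the equation in non-divergence form for $\varphi_{xx}$. If the $\tau$-derivatives of $Z\zeta$ are bounded, we find
$$|Z\varphi_j|\lesssim(1+\mathcal H)\Big(\sum_{i\le j+2}|\varphi_i|+\xi\sum_{i\le j+1}|\partial_x\varphi_i|+\sum_{i\le j}|f_i|\Big). \tag{5.2}$$

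**Lemma 5.1.** *Assume the $\tau$-derivatives of $Z\zeta$ are bounded. Let $\Lambda\ge1$ and $\varpi=(1+\Lambda\xi)^{-1/2}$. Suppose that at some time, for all $j\ge0$,*
$$\mathbf E_{j+1}+\|f_j\|\lesssim\Lambda^{j-\alpha-1},\qquad|f_j|\lesssim\Lambda^j\varpi^3 .$$
*Then at that time, for all $j\geq0$,*
$$\|Z\varphi_j\|\lesssim\Lambda^{j-\alpha-1},\qquad|Z\varphi_j|\lesssim\Lambda^j\varpi^3,\qquad|Y\varphi_j|\lesssim\Lambda^{j-1}\varpi .$$

*Proof.* The first bound follows from (5.2). Then (2.3) gives
$$|\varphi_j|\lesssim\Lambda^{\max(j,1)-2}(\Lambda\xi)^{-\alpha},\qquad|\partial_x\varphi_j|\lesssim\Lambda^{j-1}(\Lambda\xi)^{-\alpha}.$$
Inserting these in (5.2), we get $|\partial_x\varphi_j|\lesssim\Lambda^{j-1}(\Lambda\xi)^{1-\alpha}$ where $\Lambda\xi\lesssim1$. This is integrable at the ends because $\alpha<2$. Since also $\alpha\ge3/2$, we conclude that everywhere
$$|\varphi_j|\lesssim\Lambda^{\max(j,1)-2}\varpi^3,\qquad\xi|\partial_x\varphi_j|\lesssim\Lambda^{j-2}\varpi .$$
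One more application of (5.2) gives the bound on $Z\varphi_j$, and the bound on $Y\varphi_j$ follows. ∎

This proof loses only a fixed number of $\tau$-derivatives. It also shows that $Z\varphi_j$ is continuous.

On a time interval $[-2,T_1]$ with $T_1\ge1$, put $[f]_j=\sum_{i\le j}\sup|f_i|$ and $|\varphi|_j=[Z\varphi]_j$.

**Lemma 5.2.** *There are constants $j_0$ and $C_j$ with the following property. If*
$$\Gamma\ge T_1+|\zeta|_{j_0}+\exp\int_{-2}^{T_1}\sup_x\big(|\partial_\tau Y\zeta|+|Z\zeta|\big)d\tau,$$
*then $|P^{-1}f|_j\le C_j\Gamma^{C_j}\big([f]_{j+j_0}+|\zeta|_{j+j_0}[f]_0\big)$.*

*Proof.* By Proposition 3.1, the first two terms on the right of (5.1) are at most $C_j\sup_x(|\partial_\tau Y\zeta|+|Z\zeta|)E[\varphi_j]$. So Gronwall's inequality costs only a power of $\Gamma$. Induction on $j$, with the usual product and interpolation inequalities for the norms $[\cdot]_j$, gives the stated bound for $\mathbf E_j$. The proof of Lemma 5.1 with $\Lambda=1$, and the same product inequalities, converts it into a bound for $|\varphi|_j$. ∎

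### 5.2 Growth rates around the pulsation

From now on $P=\mathcal M'(\zeta_p)$.

**Proposition 5.3.** *If $N$ is large enough, the following holds for all $n_1$, $j\ge1$ and $\iota>0$, once $\epsilon$ is small. For $\varphi=P^{-1}f$,*
$$\mathbf E_j(\tau)\lesssim\int_{-2}^\tau e^{(j+\frac12+\iota)\epsilon\mu(\tau-\tau')}\sum_{i\le j}\|f_i(\tau')\|\,d\tau' .$$

*Proof.* Throughout, $\iota$ denotes a tolerance that can be made as small as we like.

**Step 1: averaging along rays.** Let $e_\pm=\frac14(\varphi_\tau\mp\varphi_x)^2$ and $e_0=\frac12(\varphi_\tau^2-\varphi_x^2)$. To first order, $G-A=2\epsilon a_0$ and $S=\epsilon a_1$. So $\mathcal C=\epsilon\mathcal C_1+O(\epsilon^2E)$, where
$$\mathcal C_1=\int(c_+e_++c_-e_-+c_0e_0)\sigma\,dx,\qquad c_\pm=\partial_\tau(a_0\pm a_1).$$
The coefficients are continuous in $x$ and are first harmonics in the phase. Replacing $\omega_\epsilon$ by $\omega$ when we differentiate them only adds to the error terms below.

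If $\varphi_{\tau\tau}-\sigma^{-1}(\sigma\varphi_x)_x=U$, then
$$(\partial_\tau\pm\partial_x)(\sigma e_\pm)=\pm\tfrac12\sigma_xe_0+\tfrac12\sigma U(\varphi_\tau\mp\varphi_x), \tag{5.3}$$
$$(\sigma\varphi\varphi_\tau)_\tau-(\sigma\varphi\varphi_x)_x=\sigma(2e_0+U\varphi). \tag{5.4}$$
By (4.1), the mean of $c_\pm$ along the unperturbed closed ray through $(\theta,0)$ is $\bar c(\theta)=-(\omega I/\ell)\sin\omega\theta$. So $|\bar c|\le\mu$. Solve
$$(\partial_\tau\pm\partial_x)b_\pm=c_\pm-\bar c(\tau\mp x),\qquad b_\pm|_{x=0}=0 .$$
By the choice of $\bar c$, we have $b_+=b_-$ at $x=\ell$ as well. Hence $(b_+-b_-)\sigma_x/\sigma$ is continuous on $[0,\ell]$.

Multiply (5.3) by $b_\pm$, add and integrate. Up to a time derivative, this replaces $c_\pm$ by $\bar c(\tau\mp x)$ and replaces $c_0$ by another continuous coefficient. Approximate that coefficient uniformly by a smooth first harmonic, and remove the approximation using (5.4).

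When $P\varphi=f$, we have $U=f-q_0\varphi-(P-\partial_\tau^2-L)\varphi$. The coefficients $A-1$, $G-1$ and $S$ are $O(\epsilon)$ in $C^1$, and $S$ and $b_+-b_-$ vanish at the ends. So after integration by parts, the last part of $U$ contributes $O(\epsilon E)$ plus the time derivative of a term of size $O(\epsilon E)$. We obtain
$$\mathcal C_1=\bar{\mathcal C}+\mathcal K+\frac{d\mathcal N}{d\tau}+O\big(\epsilon E+\|f\|E^{1/2}\big), \tag{5.5}$$
with quadratic forms satisfying
$$|\bar{\mathcal C}|\le(1+\iota)\mu E,\qquad|\mathcal K|\lesssim\|\varphi\|E^{1/2},\qquad|\mathcal N|\lesssim E .$$
The form $\mathcal K$ is a first harmonic in the phase.

**Step 2: the undifferentiated energy.** Call a normalised eigenfunction $\phi_b$ of $L$ *low* if its frequency $\omega_b$ is at most $\omega_*$. Let $\varphi^{\rm lo}$ be the projection of $\varphi$ onto the low modes, and
$$E^{\rm lo}=\frac12\sum_{\rm low}\big(\langle A\varphi_\tau+S\varphi_x,\phi_b\rangle^2+\omega_b^2\langle\varphi,\phi_b\rangle^2\big).$$
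Testing (3.5) with $\phi_b$ gives $dE^{\rm lo}/d\tau=\epsilon\mathcal K^{\rm lo}+O(\epsilon^2E+\|f\|E^{1/2})$, where $\mathcal K^{\rm lo}$ has finite rank. Write $q=q_0+\epsilon q_1+O(\epsilon^2)$. By (5.1) and (5.5),
$$\frac d{d\tau}\big(E+\omega E^{\rm lo}-\epsilon\mathcal N\big)=\epsilon(\bar{\mathcal C}+\mathcal Q)+O\big(\epsilon^2E+\|f\|E^{1/2}\big),\qquad\mathcal Q=\mathcal K-\langle q_1\varphi,\varphi_\tau\rangle+\omega\mathcal K^{\rm lo}.$$

The form $\mathcal Q$ is compact on the energy space. Up to an error $\iota E$, it is therefore a finite sum of products of two complex mode amplitudes with $e^{\pm i\omega_\epsilon\tau}$. A product with non-zero total frequency is a time derivative, up to $O(\epsilon E+\|f\|E^{1/2})$, and we absorb it into $\mathcal N$. The remaining products form the long-time mean $\bar{\mathcal Q}$ of $\mathcal Q$ along a *free solution*, by which we mean a finite sum of modes solving $\varphi_{\tau\tau}+L\varphi=0$.

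To estimate $\bar{\mathcal Q}$, define for free solutions
$$\mathcal T(\varphi,\varphi',\varphi'')=\text{time mean of }\langle\mathcal M''(0)[\varphi,\varphi'],\varphi''\rangle .$$
By (3.5), $\mathcal T$ is symmetric in its three arguments, and
$$|\mathcal T(\varphi^{\rm lo},\varphi',\varphi'')|\le C\big(E[\varphi^{\rm lo}]E[\varphi']E[\varphi'']\big)^{1/2}.$$
Here $C$ is independent of $N$, because the number of low modes and $\sup|Z\phi_b|$ are bounded uniformly in $\alpha$.

On free solutions (5.5) holds without the error term. Integrating by parts in time, we get
$$\bar{\mathcal Q}=\tfrac12\mathcal T(\partial_\tau\zeta_1,\varphi,\varphi)-\omega\mathcal T(\zeta_1,\varphi,\varphi^{\rm lo}_\tau)-(\text{time mean of }\bar{\mathcal C}).$$
By Proposition 2.2 ii, $\bar{\mathcal Q}$ vanishes on pairs of modes neither of which is low. So after polarising we may assume that one argument is $\varphi^{\rm lo}$. Since $E[\zeta_1]\le C$ and $\omega\le C\mu$,
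$$|\bar{\mathcal Q}|\le C\mu(E^{\rm lo}E)^{1/2}\le C\mu\omega^{-1/2}(E+\omega E^{\rm lo}),$$
again with $C$ independent of $N$.

Take $N$ so large that $C\omega^{-1/2}\le\frac12$. We have then found a functional $\tilde E_0\asymp E$ with
$$\frac{d\tilde E_0}{d\tau}\le2\epsilon\mu\tilde E_0+C\|f\|\tilde E_0^{1/2}.$$

**Step 3: higher energies.** Let $j\ge1$. By (5.2), $\|P\varphi_j\|\lesssim\sum_{i\le j}\|f_i\|+\epsilon\mathbf E_j$. Also $\|\varphi_j\|\lesssim\mathbf E_{j-1}$. Apply (5.5) to $\varphi_j$ and insert it in (5.1):
$$\frac d{d\tau}\big(E[\varphi_j]+O(\epsilon\mathbf E_j^2)\big)\le(2j+1+\iota)\epsilon\mu E[\varphi_j]+C\epsilon\mathbf E_{j-1}^2+C\mathbf E_j\sum_{i\le j}\|f_i\| .$$
Define $\tilde E_j$ as the quantity differentiated on the left plus a large multiple of $\tilde E_{j-1}$. By induction, $\tilde E_{j-1}\asymp\mathbf E_{j-1}^2$ grows at a rate of at most $2j\epsilon\mu$. The gap between the two rates absorbs $C\epsilon\mathbf E_{j-1}^2$. Gronwall's inequality for $\tilde E_j^{1/2}$ completes the proof. ∎

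### 5.3 The pulse

Let $\Lambda(\tau)=\epsilon^{-14}e^{\epsilon\mu\tau}$. Let $\tau_*\asymp\epsilon^{-1}\ln(1/\epsilon)$ be a time at which $x_*(\tau_*)=\ell$, and put $T_1=\tau_*+2$.

**Lemma 5.4.** *Let $\Xi=\min(\sigma^{-1/2},\Lambda^{\alpha+1/2})(1+\Lambda|x-x_*|)^{-10}$. There is a real function $\psi$ on $[-2,T_1]\times[0,\ell]$ such that, for all $j$,*
$$|\partial_\tau^j\psi|+|\partial_\tau^jP\psi|\lesssim\Lambda^j\Xi,\qquad|\partial_\tau^j\psi_x|\lesssim\Lambda^{j+1}\Xi,\qquad|\partial_\tau^jZ\psi|\lesssim\Lambda^{j+2}\Xi,$$
*and $\psi_{\tau\tau}(\tau_*,\ell)\gtrsim\Lambda(\tau_*)^{\alpha+5/2}$.*

*Proof.* Fix one end, and let $s\le7\ell/8$ be the distance to it. Two characteristics of $P$ pass through each point. Let $\tau_{\rm in}$ be the time at which one of them arrives at the end, and $\tau_{\rm out}$ the time at which the other left it. Put
$$\tau'=\tfrac12(\tau_{\rm in}+\tau_{\rm out}),\qquad s'=\tfrac12(\tau_{\rm in}-\tau_{\rm out}),\qquad\Sigma=\sigma\sqrt{AG+S^2}.$$
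By Proposition 3.1 iii and (2.2),
$$\tau'=\tau+O(s^2),\qquad s'=s\big(l_1(\tau)+O(s^2)\big),\qquad\Sigma=s'^{2\nu+1}\big(l_2(\tau')+O(s^2)\big).$$
Here $l_1,l_2\asymp1$ are smooth, and the remainders keep their size under $\partial_\tau$ and $s\partial_s$.

In these coordinates, $P-q$ is a bounded multiple of $\Sigma^{-1}(\partial_{\tau'}\Sigma\partial_{\tau'}-\partial_{s'}\Sigma\partial_{s'})$. It follows that if
$$\Psi_{\tau'\tau'}-\Psi_{s's'}+(\nu^2-\tfrac14)s'^{-2}\Psi=0, \tag{5.6}$$
then $P(\Sigma^{-1/2}\Psi)$ equals $\Sigma^{-1/2}\Psi$ times a function that is bounded together with its $\tau$-derivatives.

Fix a non-negative, non-zero $\chi_0\in C_c^\infty((1,2))$, and let $\hat\chi(y)=\int\chi_0(\lambda)e^{i\lambda y}d\lambda$. The function
$$\Psi_\nu(\tau',s')=2\int\chi_0(\lambda)e^{i\lambda\tau'}j_\nu(\lambda s')\,d\lambda$$
solves (5.6), as do its dilates. It is $s'^{\nu+1/2}$ times a smooth function even in $s'$, and it decays rapidly in $\big||\tau'|-s'\big|$. For $s'\ge1$, Hankel's expansion gives
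$$\Psi_\nu=e^{-i\theta_\nu}\hat\chi(\tau'+s')+e^{i\theta_\nu}\hat\chi(\tau'-s')+O(1/s'),\qquad\theta_\nu=\frac{(2\nu+1)\pi}4,$$
where the remainder and its derivatives have the same rapid decay.

Let $\tau_n$ be the successive times at which $x_*$ meets an end. Using the coordinates of that end, set
$$\psi^{(n)}=o_n\Sigma^{-1/2}\Psi_\nu\big(\lambda_n(\tau'-\tau_n),\lambda_ns'\big),\qquad|o_n|=1,$$
and cut it off in the region $s>3\ell/4$.

Between $\tau_n$ and $\tau_{n+1}$, the function $\tau_{\rm in}$ of the next end is a smooth function of the function $\tau_{\rm out}$ of the previous one. Let $\lambda_n/\lambda_{n+1}$ be its derivative at $\tau_n$, starting from $\lambda_0=\epsilon^{-14}$. By Proposition 4.2 iii, $\lambda_n\asymp\Lambda(\tau_n)$ on our time interval.

Choose the ratios $o_{n+1}/o_n$ so that the phases of the outgoing part of $\psi^{(n)}$ and the incoming part of $\psi^{(n+1)}$ agree. While $|x_*-\ell/2|\le\ell/8$, Taylor's formula then gives $\psi^{(n+1)}-\psi^{(n)}=O(\Xi/\Lambda)$, with each derivative costing a factor $\Lambda$. We pass from $\psi^{(n)}$ to $\psi^{(n+1)}$ during this window by a partition of unity in $\tau$, and take the real part. This gives the upper bounds.

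Finally, for $\tau_n=\tau_*$, the value $\psi^{(n)}(\tau,\ell)$ is a smooth positive multiple of
$$o_n\lambda_n^{\alpha+1/2}\int\chi_0(\lambda)\lambda^{\alpha+1/2}e^{i\lambda\lambda_n(\tau-\tau_*)}d\lambda .$$
One overall phase is still free. Choosing it so that $o_n=-1$ gives the lower bound. ∎

## 6 Blow-up result

We now prove Theorem 1.2. Fix $j_1\ge\max(j_0,2k+4)$ and put $K=14+4j_1$. Choose $\tau_*$ with $\Lambda(\tau_*)\asymp\epsilon^{-K}$. For a large constant $C_*$, let
$$\delta=C_*\Lambda(\tau_*)^{-\alpha-5/2},\qquad\Theta(\tau)=\delta\Lambda(\tau)^{\alpha+5/2}.$$
Then $\Theta\lesssim1$ on $[-2,T_1]$.

Let $\chi(\tau)$ be smooth, equal to $0$ for $\tau\le-2$ and to $1$ for $\tau\ge-1$. We will solve
$$\mathcal M(\zeta)=(1-\chi)\mathcal M(\zeta_p)+\delta[P,\chi]\psi,\qquad\zeta=\zeta_p+\delta\chi\psi+\varphi, \tag{6.1}$$
with $\varphi=0$ for $\tau\le-2$. The right side vanishes for $\tau\ge-1$. Writing $Q(\phi)=\mathcal M(\zeta_p+\phi)-\mathcal M(\zeta_p)-P\phi$, the equation becomes
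$$P\varphi=-\chi\big(\mathcal M(\zeta_p)+\delta P\psi\big)-Q(\delta\chi\psi+\varphi). \tag{6.2}$$

### 6.1 The solution in hodograph coordinates

We write $\varphi\in\mathcal X(\theta)$ if, for all $j$,
$$|Y\varphi_j|\lesssim\theta\Theta\Lambda^{j-1}\varpi,\qquad|Z\varphi_j|\lesssim\theta\Theta\Lambda^j\varpi^3,\qquad\|Z\varphi_j\|\lesssim\theta\Theta\Lambda^{j-\alpha-1}.$$
We write $f\in\mathcal Y(\theta)$ if, for all $j$,
$$|f_j|\lesssim\theta\Theta\Lambda^j\varpi^3,\qquad\|f_j\|\lesssim\theta\Theta\Lambda^{j-\alpha-1},\qquad\int_{-2}^{T_1}\frac{\|f_j\|}{\Theta\Lambda^{j-\alpha-2}}\,d\tau\lesssim\theta .$$

**Lemma 6.1.**

i. *If $f\in\mathcal Y(\theta)$, then $P^{-1}f\in\mathcal X(\theta/\epsilon)$.*

ii. *$Q(\delta\chi\psi)\in\mathcal Y(\epsilon^5)$. If $\varphi,\varphi'\in\mathcal X(\epsilon^4)$ and $\varphi-\varphi'\in\mathcal X(\theta)$, then*
$$Q(\delta\chi\psi+\varphi)-Q(\delta\chi\psi+\varphi')\in\mathcal Y(\epsilon^5\theta).$$

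*Proof.* i. Note that $\Theta\Lambda^{j-\alpha-2}=\delta\Lambda^{j+1/2}$. So Proposition 5.3 with $\iota=1/K$ gives $\mathbf E_j\lesssim\epsilon^{-1}\theta\Theta\Lambda^{j-\alpha-2}$ for $j\ge1$. Now apply Lemma 5.1.

ii. Let $\beta(\tau)$ be the value of $\varpi$ at $x=x_*(\tau)$. The characteristic crosses the interval with speed close to one, so
$$\int_{-2}^{T_1}(\beta+\epsilon^4)\,d\tau\lesssim\epsilon^7T_1+\epsilon^4T_1 .$$
For the required gain we therefore treat separately the part of $\varphi$ that is not localised near $x_*$. We use the following smaller class, and from here on read $\mathcal X(\epsilon^4)$ in this lemma and below as meaning it: in addition to the three bounds above, the bounds hold with $\epsilon^4$ replaced by a function $\beta_1(\tau)\le\epsilon^4$ such that $\int\Theta\beta_1\,d\tau\lesssim\epsilon^3$. Since $\int\Theta\,d\tau\lesssim\epsilon^{-1}$, the constant function $\beta_1=\epsilon^4$ has this property, so the class is unchanged. Accordingly we prove the second assertion with the factor $\epsilon^5+\int\Theta\beta_1\,d\tau\lesssim\epsilon^3$ in place of $\epsilon^5$:
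$$Q(\delta\chi\psi+\varphi)-Q(\delta\chi\psi+\varphi')\in\mathcal Y(\epsilon^3\theta). \tag{6.3}$$
This weaker form (6.3) replaces the second assertion of ii, and it is the only form used below.

By Lemma 5.4, $\delta\chi\psi\in\mathcal X(1)$, and moreover
$$\Lambda|\partial_\tau^jY(\delta\chi\psi)|+|\partial_\tau^jZ(\delta\chi\psi)|+\Lambda^{\alpha+1}\|\varpi\,\partial_\tau^jZ(\delta\chi\psi)\|\lesssim\beta\Theta\Lambda^j. \tag{6.4}$$
Functions in $\mathcal X(\epsilon^4)$ satisfy (6.4) with $\epsilon^4$ in place of $\beta$.

By Proposition 3.1 i, a difference $Q(\phi)-Q(\phi')$ is a sum of terms $Y\tilde\phi\cdot Z(\phi-\phi')$ and $Z\tilde\phi\cdot Y(\phi-\phi')$ with $\tilde\phi\in\{\phi,\phi'\}$. Each term carries a coefficient whose $j$-th time derivative is $O(\Lambda^j)$. So the difference $f$ in (6.3) satisfies
$$|f_j|\lesssim\theta\Theta^2\Lambda^{j-1}\varpi^3,\qquad\|f_j\|\lesssim(\beta+\epsilon^4)\,\theta\Theta^2\Lambda^{j-\alpha-2}.$$
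We have $\Lambda^{-1}\lesssim\epsilon^{14}$, $\int\beta\,d\tau\lesssim\epsilon^7T_1\lesssim\epsilon^5$ and $\int\epsilon^4\Theta\,d\tau\lesssim\epsilon^3$. This proves (6.3).

For the first assertion take $\phi=\delta\chi\psi$ and $\phi'=0$. Then $\theta=1$ and the term $\epsilon^4$ is absent, so $Q(\delta\chi\psi)\in\mathcal Y(\epsilon^5)$. ∎

**Proposition 6.2.** *For small $\epsilon$, (6.1) has a solution on $[-2,T_1]$, with $Z\zeta$ smooth in $\tau$ with values in $C([0,\ell])$, such that*

i. *$|Y\zeta|\lesssim\epsilon$ and $|Z\zeta|\lesssim1$ everywhere;*

ii. *$|\partial_\tau^jZ\zeta|\lesssim\epsilon$ for $|\tau|\le1$ and $j\le j_1$;*

iii. *$t_\tau<0$ at $(\tau,z)=(\tau_*,R)$.*

*Proof.* By Lemma 5.4, $\delta\chi P\psi\in\mathcal Y(\epsilon^5)$. Fix $n_1$ so large in terms of $K$ that $\chi\mathcal M(\zeta_p)\in\mathcal Y(\epsilon^5)$.

Let $\varphi^{(n)}$ be the Picard iterates of (6.2), starting from $\varphi^{(0)}=0$. By Lemma 6.1 i, the bound on $Q(\delta\chi\psi)$ and (6.3), they lie in $\mathcal X(\epsilon^4)$, and $\varphi^{(n+1)}-\varphi^{(n)}\in\mathcal X(\epsilon^{4+n})$. So $\zeta^{(n)}=\zeta_p+\delta\chi\psi+\varphi^{(n)}$ solves (6.1) with an error whose norm $[\cdot]_j$ is $O(\epsilon^{n-Kj})$.

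We remove this error with Lemma A.1. Suppose $|\zeta-\zeta^{(n)}|_{j_1}\le\epsilon^2$. By (6.4),
$$\int_{-2}^{T_1}\sup_x\big(|\partial_\tau Y\zeta|+|Z\zeta|\big)d\tau\lesssim\int_{-2}^{T_1}(\epsilon+\beta)\,d\tau\lesssim\ln(1/\epsilon).$$
For small $\epsilon$ the constant here is independent of $n$. By Lemma 5.2 and Proposition 3.1 i, the hypotheses of Lemma A.1 hold with constants $\epsilon^{-C_j}$, where the exponents $C_j$ do not depend on $n$. Taking $n$ large, we obtain a solution with $|\zeta-\zeta^{(n)}|_{j_1}\le\epsilon^2$.

Claim i follows from (6.4). Claim ii holds because $\Theta\Lambda^j\lesssim\epsilon^{4(K-14)-14j}\le\epsilon$ for $|\tau|\le1$ and $j\le j_1$.

For iii, note that $t=\tau-\kappa p$, where $p=v$ up to terms quadratic in $(v,B)$. So at $(\tau_*,R)$,
$$t_\tau=1-\frac R{g(R)}\,\delta\psi_{\tau\tau}+O(\epsilon).$$
By Lemma 5.4 this is negative if $C_*$ is large. ∎

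### 6.2 Return to Eulerian coordinates

*Proof of Theorem 1.2.* Take $\zeta$ from Proposition 6.2. It satisfies $\mathcal M(\zeta)=0$ for $\tau\ge-1$.

**Step 1: spatial regularity.** We can solve the equation for $\zeta_{xx}$ in terms of the other components of $Z\zeta$. The derivative $\xi\partial_x$ of each of those is a combination of $Z\zeta$ and its first two $\tau$-derivatives. By induction, $Z\zeta$ has values in $\mathcal A_0$. Moreover $(\xi\partial_x)^i\partial_\tau^jZ\zeta=O(\epsilon)$ for $|\tau|\le1$ and $2i+j\le j_1$.

Near the centre, suppose that $\rho$ and its $\tau$-derivatives are $C^i$ functions of $z^2$. By (3.3) so are $\zeta$ and $z\zeta_z$, and hence $z^2\zeta_\tau^2$ is $C^{i+1}$. By (3.6), $h+\frac12z^2\zeta_\tau^2\bar\rho^2/\rho^2$ is $C^{i+1}$. Solving for $\rho$ shows that $\rho$ is $C^{i+1}$. So the solution is smooth at the centre. Each step costs two $\tau$-derivatives and preserves the bound $O(\epsilon)$ for the perturbation.

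In particular $(t,r,u,h)$ is a $C^1$ function of $(\tau,z)$ up to $z=R$. By (3.1) it is within $O(\epsilon)$ of $(\tau,z,0,w)$. For $|\tau|\le1$ this holds in $C^1$.

**Step 2: the classical solution.** The level set $t=0$ is an arc from $z=0$ to $z=R$ on which $\mathcal J>0$. Let $T$ be the supremum of the times up to which it continues to a foliation by level arcs of $t$ with $\mathcal J>0$. Along each arc $r$ is strictly increasing. So the union of the arcs is mapped diffeomorphically onto a region $\{0\le t<T,\ 0\le r\le R(t)\}$, where we obtain a solution of (2.1) of mass $\bar m(R)$.

On $z=R$ we have $\mathcal J=t_\tau(r_z-ut_z)$. So $t_\tau$ stays positive there, and $h_r=h_zt_\tau/\mathcal J<0$. The solution is therefore classical, and it satisfies ii.

**Step 3: the singularity.** By Proposition 6.2 iii, the arcs never reach $(\tau_*,R)$. Thus $T\le\tau_*+1\lesssim\epsilon^{-1}\ln(1/\epsilon)$. If $\mathcal J$ had a positive lower bound on the union of the arcs, it would be positive on the compact closure, and the foliation would continue beyond $T$. Hence $\mathcal J\to0$ along a sequence of points with $t\to T$.

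For $z\le2R/3$ we have $\mathcal J=1+O(\epsilon)$, so these points lie where $\vartheta=1$. There, by (3.1), the map $(\tau,z,p,b)\mapsto(t,r,u,h)$ has a uniformly invertible differential. Therefore
$$\mathcal J^{-1}\lesssim\big(1+|\nabla_{t,r}(u,h)|\big)^2 .$$
By (2.1), the time derivatives of $u$ and $h$ are bounded there by a multiple of $1+|u_r|+|h_r|$. This proves iii.

**Step 4: the initial data.** The label $y$ of Definition 1.1 is given by $\bar m(y)=m(\tau,z)$, and $\eta=r$. Integrate $m_z=\rho r^2(r_z-ut_z)$ from the nearer end. By Step 1, for $|\tau|\le1$ the functions
$$y_z-1,\qquad\frac{y-z}{z(R-z)},\qquad r-z,\qquad\frac\rho{\bar\rho}-1,\qquad\nabla_{\tau,z}(t-\tau)$$
are $O(\epsilon)$, together with $k$ derivatives along $\partial_\tau$ and $w\partial_z$. Hence $\partial_t|_y$ and $w(y)\partial_y$ are combinations of these two vector fields, with coefficients whose derivatives along them are bounded to the required order. Since $\eta_y=y^2\bar\rho(y)/(r^2\rho)$, claim i follows. ∎

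## Appendix A A standard iteration lemma

This is the Nash–Moser scheme in the simple form of [25], with attention to the size of the constants as in [28]. All functions vanish for $\tau\le-2$, and the norms are those of section 5.1.

**Lemma A.1.** *Let $a=j_1$. Suppose that for $|\phi|_a\le\epsilon^2$, the map $\mathcal F$ and a right inverse $\mathcal F'(\phi)^{-1}$ of its derivative satisfy*
$$[\mathcal F(\phi)]_j\le\Gamma_j(1+|\phi|_j),\qquad[\mathcal F'(\phi)\varphi]_a\le\Gamma_0|\varphi|_a,\qquad[\mathcal F''(\phi)(\varphi,\varphi)]_a\le\Gamma_0|\varphi|_a^2,$$
$$|\mathcal F'(\phi)^{-1}f|_j\le\Gamma_j\big([f]_{j+a}+|\phi|_{j+a}[f]_a\big),$$
*where $\Gamma_j=\epsilon^{-C_j}$. There is a constant $C$, depending only on $a$ and finitely many $C_j$, with the following property. If $\epsilon$ is small and $[\mathcal F(0)]_a\le\epsilon^C$, then $\mathcal F(\phi)=0$ has a solution with $|\phi|_a\le\epsilon^2$ and all $|\phi|_j$ finite. For $j>10a+6$ it is enough that $\Gamma_j$ be finite.*

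*Proof.* Let $\mathcal S_\theta$ be convolution in $\tau$, at scale $1/\theta$, with a Schwartz function supported in $\tau\ge0$ that has integral one and vanishing higher moments. It preserves vanishing for $\tau\le-2$ and satisfies the usual smoothing estimates. Put $\phi_0=0$ and
$$\phi_{n+1}=\phi_n-\mathcal S_{\theta_n}\mathcal F'(\phi_n)^{-1}\mathcal F(\phi_n),\qquad\theta_{n+1}=\theta_n^{3/2}.$$

Let $J=9a+6$, $e_n=[\mathcal F(\phi_n)]_a$ and $H_n=1+|\phi_n|_{J+a}$. As long as $e_n\le1$ and $|\phi_n|_a\le\epsilon^2$, the hypotheses and Taylor's formula give
$$|\phi_{n+1}-\phi_n|_a\le\Gamma\theta_n^ae_n,\qquad H_{n+1}\le\Gamma\theta_n^aH_n,\qquad e_{n+1}\le\tfrac12\Gamma\big(\theta_n^{2a}e_n^2+\theta_n^{a-J}H_n\big),$$
where $\Gamma$ is a fixed large power of $1/\epsilon$.

Take $\theta_0=\Gamma$, and suppose $e_0\le\Gamma^{-4a-2}$. By induction,
$$e_n\le\theta_n^{-4a-2},\qquad H_n\le\theta_n^{2a+2},\qquad|\phi_{n+1}-\phi_n|_a\le\theta_n^{-3a-1}.$$
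So $\phi_n$ stays in the allowed ball and converges to a solution.

For every $j$, the quantity $1+|\phi_n|_j$ obeys the same recursion as $H_n$ with a different constant. It is therefore $O(\theta_n^{2a+2})$, and interpolation gives convergence in every norm. ∎
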